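# Geodesic conjugacy rigidity of two-step nilmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact nilmanifold whose geodesic flow is topologically conjugate to that of a compact two-step nilmanifold is isometric to it. This settles a question of Eberlein and of Gordon and Mao. The main step shows that the almost inner derivation attached to a conjugacy is inner. In any step, the geodesic flow determines the maximal two-step quotient. We also prove rigidity against non-homogeneous manifolds. In particular, Heisenberg manifolds with short central circles are $C^1$-conjugacy rigid among all closed Riemannian manifolds.

## 1. Introduction

All manifolds are smooth and connected. A *$C^r$ conjugacy* between closed Riemannian manifolds $M,M'$ is a $C^r$ diffeomorphism $F:SM\to SM'$ of unit tangent bundles that commutes with the geodesic flows. For $r=0$ it is a homeomorphism.

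A *compact nilmanifold* is a quotient $M=\Gamma\backslash N$ of a simply connected nilpotent Lie group by a lattice, with a metric induced by a left-invariant metric $g$. It is *two-step* if $[N,N]$ is nontrivial and central.

Eberlein [E] and Gordon–Mao [GM] asked which two-step nilmanifolds are determined, among nilmanifolds, by their geodesic flows. The usual invariants cannot decide this. The almost inner automorphisms of Gordon and Wilson [GW] give continuous families of non-isometric two-step nilmanifolds with the same Laplace spectrum and the same marked length spectrum.

### Previous results

- Eberlein [E] showed that two-step nilmanifolds with conjugate geodesic flows differ by a $\Gamma$-almost inner automorphism.
- Gordon and Mao [GM] showed that this automorphism is almost inner "of continuous type". They proved $C^0$ rigidity for special classes, including Heisenberg type. They proved $C^2$ rigidity for generic two-step nilmanifolds and for those strongly in resonance.
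- Gordon, Mao and Schueth [GMS] proved rigidity for all two-step nilmanifolds when the conjugacy is symplectic.
- Fanaï [F] proved $C^0$ rigidity for two-step nilmanifolds that are strongly in resonance and satisfy a uniformity condition.

Each of these rigidity theorems restricts either the nilmanifold or the conjugacy. All of them assume that $M'$ is also a nilmanifold.

### New results

**Theorem A.** *Let $M$ be a compact two-step nilmanifold and $M'$ a compact nilmanifold. If their geodesic flows are $C^0$ conjugate, then $M$ and $M'$ are isometric.*

Thus the topological dynamics of the geodesic flow distinguishes any two non-isometric members of a two-step Gordon–Wilson family. In contrast, Kuwabara showed that for some of these families the flows are symplectically conjugate on dense open sets (see the introduction of [GM]).

Theorem A is a special case of a result in arbitrary step. Put $N^3=[N,[N,N]]$, and let $\overline M=\Gamma N^3\backslash N$ with the quotient metric.

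**Theorem B.** *Let $F$ be a $C^0$ conjugacy between compact nilmanifolds $M=\Gamma\backslash N$ and $M'=\Gamma'\backslash N'$ of dimension at least $3$. Let $\Phi:N\to N'$ be the isomorphism extending $F_*:\Gamma\to\Gamma'$. Then for some $q\in N$ the map $p\mapsto\Phi(pq)$ induces an isometry $\overline M\to\overline{M'}$.*

In the next two theorems $M'$ need not be locally homogeneous.

**Theorem C.** *Let $M$ be a compact two-step nilmanifold, and let $M'$ be any closed Riemannian manifold with $\dim\operatorname{Isom}(M')\ge\dim\operatorname{Isom}(M)$. If their geodesic flows are $C^0$ conjugate, then $M$ and $M'$ are isometric.*

**Theorem D.** *Let $M=\Gamma\backslash N$ be a compact nilmanifold with $\dim[N,N]=1$. Let $\ell_0$ be the length of the orbits of $[N,N]$ in $M$, and let $\lambda$ be the maximum of $|[U,W]|$ over unit vectors $U,W$ of the Lie algebra. Assume $\ell_0\lambda\le2\pi$. Then every closed Riemannian manifold $M'$ whose geodesic flow is $C^1$ conjugate to that of $M$ is isometric to $M$. A $C^0$ conjugacy suffices if $\operatorname{vol}M'\le\operatorname{vol}M$.*

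For example, Theorem D applies to the standard Heisenberg manifolds $H_{2m+1}(\mathbb Z)\backslash H_{2m+1}(\mathbb R)$, where $\ell_0=\lambda=1$. We do not claim full rigidity in step three or more, nor rigidity of every two-step nilmanifold among all Riemannian manifolds.

### Method

Our main step resembles the idea of *fixed vectors* due to Burde, Dekimpe and Verbeke [BDV, §3]. They write an almost inner derivation as $D(V)=[V,\xi(V)]$, with a nonlinear witness map $\xi$. They then compare a single coordinate of $\xi$ at different points, and use the comparison to replace $\xi$ by a constant.

Their comparisons are algebraic and use a basis. We use the moving coordinate $\langle\xi(V),V\rangle$, and compare its values along geodesics that turn very slowly. The comparison needs only that the conjugate geodesics have speed at most one, so no differentiability of $F$ is required. The displacement function and the continuous witness used below appear in [GM]. We prove what we need about them.

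## 2. Preliminaries

We use standard facts about lattices in nilpotent groups [R, Ch. II]. In particular, an isomorphism of lattices extends to the ambient groups.

Let $M=\Gamma\backslash N$ have dimension $d\ge3$ and arbitrary step. Let $\mathfrak n$ be the Lie algebra of $N$, and put $\mathfrak n^2=[\mathfrak n,\mathfrak n]$ and $\mathfrak n^3=[\mathfrak n,\mathfrak n^2]$. Set
$$\mathfrak v=(\mathfrak n^2)^\perp,\qquad \mathfrak z=\mathfrak n^2\cap(\mathfrak n^3)^\perp,\qquad k=\dim\mathfrak v\ge2 .$$
Let $S$ be the unit sphere of $\mathfrak v$. Let $\pi:N\to\mathfrak v$ be the abelianization, and let $L=\pi(\Gamma)$, a lattice in $\mathfrak v$.

Tangent vectors are identified with elements of $\mathfrak n$ by left translation. The velocity $U(t)$ of a geodesic satisfies Euler's equation $\langle\dot U,W\rangle=\langle U,[U,W]\rangle$ for all $W\in\mathfrak n$.

From now on we identify $\mathfrak v\oplus\mathfrak z$ with $\mathfrak n/\mathfrak n^3$, and brackets are taken in this quotient. For $Z\in\mathfrak z$, define the skew-symmetric map $J_Z$ of $\mathfrak v$ by
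$$\langle J_ZV,W\rangle=\langle Z,[V,W]\rangle .$$
If $Z\ne0$, then $J_Z\neq0$. By Euler's equation, a geodesic with initial velocity $V+Z\in\mathfrak v\oplus\mathfrak z$ has velocity
$$e^{tJ_Z}V+Z. \tag{1}$$
Hence
$$X=M\times\{U\in\mathfrak v\oplus\mathfrak z:|U|=1\}$$
is a compact invariant subset of $SM$.

For $V\in S$, the geodesics with velocity $V$ are the orbits of the flow $p\mapsto p\exp(tV)$ on $M$. We call them *horizontal*. We need two facts about these flows.

**(H1)** A continuous function on $M$ that is non-increasing along this flow is constant along it. Indeed, the flow preserves Haar measure, which is finite and has full support.

**(H2)** For a dense set of $V\in S$, every orbit is dense in $M$. Indeed, a nilflow is minimal if and only if the induced linear flow on the torus $\mathfrak v/L$ is minimal [AGH].

Finally, let $c(t)$ be a curve in $N/N^3$ with velocity $W+Y\in\mathfrak v\oplus\mathfrak z$. If $a(t)\in\mathfrak v$ and $b(t)\in\mathfrak z$, then the curve $c\exp(a+b)$ has velocity
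$$(W+\dot a)+\Big(Y+\dot b+[W,a]+\tfrac12[\dot a,a]\Big). \tag{2}$$
This follows from $\exp U\exp U'=\exp(U+U'+\frac12[U,U'])$.

## 3. Fixing the witness

Given $V\in S$ and a unit vector $Z\in\mathfrak z$, write $J=J_Z$ and $V_s=e^{sJ}V$.

**Lemma 1.** *Let $D:\mathfrak v\to\mathfrak z$ be linear and $\xi:S\to\mathfrak v$ continuous, with $DV=[V,\xi(V)]$ on $S$. Put $f(V)=\langle\xi(V),V\rangle$. Suppose that for all $V\in S$, all unit $Z\in\mathfrak z$ and all $s\ge0$,*
$$f(V_s)-f(V)\le\int_0^s\langle\xi(V_\sigma),JV_\sigma\rangle\,d\sigma. \tag{3}$$
*Then there is $\eta\in\mathfrak v$ such that $DW=[W,\eta]$ for all $W\in\mathfrak v$.*

*Proof.* Applying (3) to the pair $(V_s,-Z)$ gives the opposite inequality, so (3) is an equality. Its integrand equals
$$\langle Z,[V_\sigma,\xi(V_\sigma)]\rangle=\langle Z,DV_\sigma\rangle .$$
Writing $D^*$ for the adjoint of $D$, we obtain
$$f(e^{sJ}V)-f(V)=\int_0^s\langle e^{-\sigma J}D^*Z,V\rangle\,d\sigma. \tag{4}$$

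Let $dV$ be the rotation-invariant probability measure on $S$. It satisfies $k\int_S\langle W,V\rangle V\,dV=W$ for all $W\in\mathfrak v$. Define
$$\eta=k\int_S f(V)\,V\,dV ,$$
which does not depend on $Z$. Multiply (4) by $kV$ and integrate over $S$. Since $e^{sJ}$ is orthogonal, this gives
$$e^{-sJ}\eta-\eta=\int_0^se^{-\sigma J}D^*Z\,d\sigma .$$
Differentiating at $s=0$ yields $D^*Z=-J_Z\eta$. Hence
$$\langle Z,DW\rangle=-\langle J_Z\eta,W\rangle=\langle Z,[W,\eta]\rangle$$
for all $Z$ and $W$. ∎

The next proposition supplies hypothesis (3). A dot denotes differentiation along the geodesic flow.

**Proposition 2.** *Let $a:X\to\mathfrak v$ be continuous, and $C^1$ along each orbit. Suppose that $|W+\dot a|\le1$ at every point $(p,W+Y)\in X$, where $W\in\mathfrak v$ and $Y\in\mathfrak z$.*

1. *There is a continuous map $\xi:S\to\mathfrak v$ with $a(p,V)=\xi(V)$ for all $p\in M$ and $V\in S$.*
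2. *If a linear map $D:\mathfrak v\to\mathfrak z$ satisfies $DV=[V,\xi(V)]$ on $S$, then $D=[\,\cdot\,,\eta]$ for some $\eta\in\mathfrak v$.*

*Proof.* Fix $V\in S$. On $M\times\{V\}$ the hypothesis reads $2\langle\dot a,V\rangle\le-|\dot a|^2$. By (H1), $\langle a,V\rangle$ is constant along orbits, and therefore $\dot a=0$. By (H2), $a(\cdot,V)$ is constant for a dense set of $V$. By continuity it is constant for every $V\in S$. This proves the first statement.

For the second, let $0<\varepsilon<1$ and $r=\sqrt{1-\varepsilon^2}$. Put
$$\delta(\varepsilon)=\sup|a(p,rV+\varepsilon Z)-\xi(V)|,$$
where the supremum is over $p\in M$, $V\in S$ and unit $Z\in\mathfrak z$. Since $a$ is uniformly continuous, $\delta(\varepsilon)\to0$ as $\varepsilon\to0$.

Take an orbit with initial velocity $rV+\varepsilon Z$, and use the slow time $s=\varepsilon t$. By (1), its velocity is $rV_s+\varepsilon Z$. Let $A(s)$ be the value of $a$ along this orbit. Then
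$$\dot a=\varepsilon A',\qquad |A(s)-\xi(V_s)|\le\delta(\varepsilon). \tag{5}$$
The hypothesis gives $r+\varepsilon\langle A',V_s\rangle\le1$. Thus $\langle A',V_s\rangle\le(1-r)/\varepsilon\le\varepsilon$, and
$$\frac d{ds}\langle A,V_s\rangle\le\varepsilon+\langle A,JV_s\rangle .$$
Integrate from $0$ to a fixed $s$ and let $\varepsilon\to0$. By (5), the limit is (3). Now apply Lemma 1. ∎

## 4. Proof of Theorems A and B

Since $d\ge3$, we have $\pi_1(SM)=\Gamma$, and likewise for $M'$. Use $\Phi$ to identify $(N',\Gamma')$ with $(N,\Gamma)$. We then have two left-invariant metrics $g,g'$ on $N$ and a $\Gamma$-equivariant lift $\widetilde F$ of $F$.

Write the footpoint of $\widetilde F(p,U)$ as $pB(p,U)$. The map $B$ is $\Gamma$-invariant, so it descends to a continuous map $SM\to N$. For each unit-speed $g$-geodesic $c$, the curve $cB$ is a unit-speed $g'$-geodesic. In particular, $B$ is smooth along orbits.

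On $X$, write the image of $B$ in $N/N^3$ as $\exp(a+b)$, with $a\in\mathfrak v$ and $b\in\mathfrak z$. Both functions are continuous and bounded. Let $|\cdot|'$ be the quotient norm of $g'$ on $\mathfrak n/\mathfrak n^3$. Projection does not increase speed, so

$$\text{the vector (2) has } |\cdot|'\text{-norm at most }1\text{ along every orbit in }X. \tag{6}$$

**Step 1: the metrics agree on $\mathfrak n/\mathfrak n^2$.** Along a horizontal orbit, $V+\dot a$ has norm at most $1$ for the quotient norm of $g'$ on $\mathfrak n/\mathfrak n^2$. Its long-time average is $V$, because $a$ is bounded. So the quotient norm of $g'$ is at most that of $g$. Using $F^{-1}$ gives equality.

The $|\cdot|'$-orthogonal complement of $\mathfrak z$ is the graph of a linear map $D:\mathfrak v\to\mathfrak z$. Therefore
$$(|W+Y|')^2=|W|^2+(|Y-DW|')^2\qquad(W\in\mathfrak v,\ Y\in\mathfrak z). \tag{7}$$
By (6) and (7), Proposition 2 applies to $a$.

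**Step 2: removing $D$.** On a horizontal orbit we have $a=\xi(V)$, so the vector (2) is $V+\dot b+[V,\xi(V)]$. By (6) and (7),
$$\dot b+[V,\xi(V)]=DV .$$
Since $b$ is bounded, $DV=[V,\xi(V)]$. So $D$, extended by zero on $\mathfrak z$, is an almost inner derivation with witness $\xi$. Proposition 2 gives $D=[\,\cdot\,,\eta]$.

Right translation by $q=\exp\eta$ commutes with $\Gamma$. By (2), its differential on $N/N^3$ is $W+Y\mapsto W+Y+DW$. Replace $g'$ by its pullback under this translation, and change $F,a,b,\xi$ accordingly. We may then assume
$$(|W+Y|')^2=|W|^2+(|Y|')^2. \tag{8}$$

**Step 3: the metrics agree on $\mathfrak n^2/\mathfrak n^3$.** Fix $Z\in\mathfrak z$ with $|Z|=1$, and put
$$\kappa=\max\{\langle Z,Y\rangle:Y\in\mathfrak z,\ |Y|'\le1\}.$$
We show that $\kappa\ge1$.

Let $\lambda=\|J_Z\|>0$, and choose $V\in S$ with $J^2V=-\lambda^2V$. Then $V_s$ has period $\tau=2\pi/\lambda$. Consider an orbit with initial velocity $rV+\varepsilon Z$, and use the notation of (5).

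For every $Y\in\mathfrak z$ we have $(|Y|')^2\ge2\varepsilon\langle Z,Y\rangle-\varepsilon^2\kappa^2$. Apply this to the $\mathfrak z$-component of (2). With (6) and (8), it gives
$$1\ge|rV_s+\dot a|^2+2\varepsilon\Big(\varepsilon+\langle Z,\dot b\rangle+r\langle JV_s,a\rangle+\tfrac12\langle J\dot a,a\rangle\Big)-\varepsilon^2\kappa^2 .$$
Rearranging and dividing by $\varepsilon^2$, we get
$$\kappa^2-1\ \ge\ \frac2\varepsilon\,\frac d{ds}\Big(r\langle V_s,A\rangle+\varepsilon\langle Z,b\rangle\Big)+|A'|^2+\langle JA',A\rangle . \tag{9}$$

We estimate the last two terms over one period. Let $R=\max_X|a|$, and put
$$\Delta=A(\tau)-A(0),\qquad P(s)=A(s)-s\Delta/\tau .$$
By (5), $|\Delta|\le2\delta(\varepsilon)$. Also $P(0)=P(\tau)$, and $|P|\le3R$ on $[0,\tau]$. Let $\bar P$ be the mean of $P$ on this interval. Wirtinger's inequality gives
$$\Big|\int_0^\tau\langle JP',P\rangle\,ds\Big|\le\lambda\|P'\|_{L^2}\|P-\bar P\|_{L^2}\le\|P'\|_{L^2}^2 .$$
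Expanding $A=P+s\Delta/\tau$ and integrating by parts, we find
$$\int_0^\tau\big(|A'|^2+\langle JA',A\rangle\big)ds=\int_0^\tau\big(|P'|^2+\langle JP',P\rangle\big)ds+\frac{|\Delta|^2}\tau+\langle J(P(\tau)-2\bar P),\Delta\rangle .$$
The right side is at least $-18\lambda R\,\delta(\varepsilon)$. The same bound holds on every interval of length $\tau$.

Now average (9) over $[0,j\tau]$ and let $j\to\infty$, keeping $\varepsilon$ fixed. The derivative term disappears, because it is the derivative of a bounded function. Hence
$$\kappa^2-1\ge-18\lambda R\,\delta(\varepsilon)/\tau .$$
Letting $\varepsilon\to0$ gives $\kappa\ge1$.

Since $Z$ was arbitrary, duality gives $|Y|'\le|Y|$ on $\mathfrak z$. Condition (8) is symmetric in the two quotient metrics, so the same argument for $F^{-1}$ gives the reverse inequality. The two metrics therefore agree on $\mathfrak n/\mathfrak n^3$. This proves Theorem B.

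In Theorem A, $\dim M'=\dim M\ge3$ by invariance of domain. Then $N'\cong N$ is two-step, so $\overline M=M$ and $\overline{M'}=M'$. Thus Theorem A follows. ∎

## 5. Non-homogeneous manifolds

From now on $N$ is two-step, so $\mathfrak n=\mathfrak v\oplus\mathfrak z$. Put $C=\exp\mathfrak z$ and $\Lambda=\Gamma\cap C$. Then $\Lambda$ is a lattice in $C$ and $\Gamma/\Lambda\cong L$.

Let $M'$ be a closed Riemannian manifold and $F:SM\to SM'$ a $C^0$ conjugacy. Then $\dim M'=d$, and $F$ identifies $\pi_1(M')$ with $\Gamma$. Lift $F$ to a $\Gamma$-equivariant conjugacy $\widetilde F:SN\to S\widetilde M'$, where $\widetilde M'$ is the universal cover. Let $y(p,U)$ be the footpoint of $\widetilde F(p,U)$.

For $\gamma\in\Lambda\setminus\{1\}$, let $\ell(\gamma)$ and $\ell'(\gamma)$ be the minimal displacements of $\gamma$ on $N$ and on $\widetilde M'$. Since $\gamma$ is central in $N$, we have $\operatorname{dist}(p,\gamma p)=\ell(\gamma)$ for every $p\in N$.

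**Lemma 3.**

1. *$\widetilde M'$ is contractible.*
2. *$\ell'(\gamma)=\ell(\gamma)$ for all $\gamma\in\Lambda\setminus\{1\}$.*
3. *For each $V\in S$ there is a $1$-Lipschitz function $u_V$ on $\widetilde M'$ with $u_V(\gamma y)=u_V(y)+\langle V,\pi(\gamma)\rangle$ for all $\gamma\in\Gamma$. Every such function increases at unit rate along each geodesic $t\mapsto y(p\exp tV,V)$.*

*Proof.* (1) The manifold $\widetilde M'$ is simply connected and noncompact, so its Euler class vanishes. The Gysin sequence gives
$$H_i(S\widetilde M')\cong H_i(\widetilde M')\oplus H_{i-d+1}(\widetilde M').$$
But $S\widetilde M'\cong SN$ is homotopy equivalent to $S^{d-1}$. So $\widetilde M'$ is acyclic, and hence contractible.

(2) In each space, the minimal displacement is the least $t>0$ for which the time-$t$ geodesic flow sends some unit vector to its $\gamma$-translate. This number is preserved by $\widetilde F$.

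(3) Using a partition of unity, choose a continuous map $\rho:\widetilde M'\to\mathfrak v$ with $\rho(\gamma y)=\rho(y)+\pi(\gamma)$. For any such $\rho$, the function $\rho(y(p,U))-\pi(p)$ is $\Gamma$-invariant. So there is a constant $K$ with
$$|\rho(y(p,U))-\pi(p)|\le K. \tag{10}$$
Every geodesic of $\widetilde M'$ corresponds to a geodesic of $N$, and $\pi$ is $1$-Lipschitz. Hence $|\rho(y)-\rho(y')|\le\operatorname{dist}(y,y')+2K$. It follows that
$$u_V(y)=\sup_{y'}\big(\langle V,\rho(y')\rangle-\operatorname{dist}(y,y')\big)$$
is finite. It is $1$-Lipschitz and has the required equivariance.

For any such $u_V$, the function $u_V(y(p,V))-\langle V,\pi(p)\rangle$ descends to $M$ and is non-increasing along $p\exp tV$. By (H1) it is constant along these orbits. ∎

We also need an identity for a unit-speed geodesic $\exp(x(t)+z(t))$ of $N$, with $x\in\mathfrak v$ and $z\in\mathfrak z$. If its velocity is $W(t)+Z$, then $\dot x=W$, $\dot z=Z+\frac12[x,W]$ and $\dot W=J_ZW$. Therefore
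$$\frac d{dt}\Big(\langle Z,z\rangle+\tfrac12\langle x,W\rangle\Big)=|Z|^2+\tfrac12|W|^2=\frac{1+|Z|^2}2 . \tag{11}$$

**Proposition 4.** *Suppose that the deck action of $\Lambda$ on $\widetilde M'$ extends to a smooth isometric action of $C$ commuting with $\Gamma$. Then $M'$ is isometric to $M$.*

*Proof.* The subgroup $\Gamma C$ of $N$ acts on $\widetilde M'$, and the torus $T=C/\Lambda$ acts on $M'$.

The action of $T$ is free. Otherwise some nontrivial element $c\Lambda$ of finite order has a fixed point. Then $\gamma^{-1}c$ fixes a point of $\widetilde M'$ for some $\gamma\in\Gamma$. A power of $\gamma^{-1}c$ is a deck transformation with a fixed point, so it is trivial. As $N$ is torsion-free, $c=\gamma\in\Lambda$, a contradiction.

Thus $M'\to Q=M'/T$ is a Riemannian submersion onto a closed $k$-manifold. The fundamental group of $Q$ is $L$, and its universal cover is $\widetilde Q=\widetilde M'/C$.

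**Step 1: $Q$ is the flat torus $\mathfrak v/L$.** By averaging over $C/\Lambda$, we may assume that each $u_V$ is $C$-invariant. It then descends to a $1$-Lipschitz function on $\widetilde Q$. By Lemma 3(3), the geodesic $y(p\exp tV,V)$ projects to a unit-speed minimizing line in $\widetilde Q$. In particular, it is orthogonal to the $C$-orbits.

So $F$ embeds $M\times S$ into the bundle of unit vectors orthogonal to the $T$-orbits. Both spaces are closed connected manifolds of dimension $d+k-1$. By invariance of domain, the embedding is onto. Every geodesic of $Q$ lifts to a geodesic orthogonal to the orbits. Hence all geodesics of $\widetilde Q$ minimize, and $Q$ has no conjugate points.

A closed Riemannian manifold without conjugate points whose fundamental group has polynomial growth is flat. This is the theorem of Burago and Ivanov [BI], in the form proved by Lebedeva [L]. Since $\pi_1(Q)$ is abelian, $Q$ is a flat torus.

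Identify $\widetilde Q$ with $\mathfrak v$ affinely and $L$-equivariantly, and apply (10) to the projection $\rho:\widetilde M'\to\widetilde Q=\mathfrak v$. The unit-speed line found above differs from $tV$ by a bounded amount, so its velocity is $V$. Hence the flat metric on $\mathfrak v$ is the given one.

**Step 2: the connection is standard.** Both $N$ and $\widetilde M'$ are principal $C$-bundles over $\mathfrak v$. The $C$-equivariant bijections between corresponding fibres form a bundle of affine spaces, which descends to $\mathfrak v/L$. A smooth section of this bundle gives a $\Gamma C$-equivariant diffeomorphism $N\to\widetilde M'$ over the identity of $\mathfrak v$.

We may thus regard the metric of $\widetilde M'$ as a metric $g'$ on $N$. At points over $x\in\mathfrak v$ it has the form
$$g'(W+Y,W+Y)=|W|^2+|Y-\omega_x(W)|_x^2 .$$
Here $\omega$ is a smooth $L$-periodic $\mathfrak z$-valued one-form on $\mathfrak v$, and $|\cdot|_x$ is a smooth $L$-periodic family of Euclidean norms on $\mathfrak z$.

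Write $y(p,U)=p\exp(a+b)$ as in Section 4. Proposition 2 again applies to $a$. Along a horizontal orbit, formula (2) and the unit-speed condition give
$$\dot b+[V,\xi(V)]=\omega_{\pi(p)+\xi(V)+tV}(V).$$
Since $b$ is bounded,
$$\lim_{t\to\infty}\frac1t\int_0^t\omega_{x+\sigma V}(V)\,d\sigma=[V,\xi(V)]\qquad\text{uniformly in }x .$$

Take Fourier coefficients on $\mathfrak v/L$. The zero mode shows that the mean $D$ of $\omega$ satisfies $DV=[V,\xi(V)]$. By Proposition 2, $D=[\,\cdot\,,\eta]$. For a nonzero frequency $m$, we get $\widehat\omega_m(V)=0$ whenever $V\perp m$. Thus $m\wedge\widehat\omega_m=0$ for all $m$, so $\omega$ is closed. Therefore $\omega=D+dh$ for a smooth periodic function $h:\mathfrak v\to\mathfrak z$.

The diffeomorphism
$$p\mapsto p\exp\big(\eta+h(\pi(p)+\eta)\big)$$
commutes with $\Gamma C$. By (2), it sends the vector $W+Y$ over $x$ to the vector $W+Y+\omega_{x+\eta}(W)$ over $x+\eta$. After pulling back by it, we may assume
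$$g'(W+Y,W+Y)=|W|^2+|Y|_x^2 .$$

**Step 3: $g'\le g$.** Let $Y\in\mathfrak z$ satisfy $\max_x|Y|_x=1$. Choose $p$ over a point where the maximum is attained. The orbit of a Killing field through a critical point of its length is a geodesic. So $p\exp tY$ is a unit-speed $g'$-geodesic.

Since $a$ and $b$ are bounded, the corresponding $g$-geodesic has $x(t)=O(1)$ and $z(t)=tY+O(1)$. Averaging (11) gives
$$\langle Z,Y\rangle=\tfrac12(1+|Z|^2).$$
Thus $Z\ne0$ and $\langle Z,Y\rangle\ge|Z|$, so $|Y|\ge1$. This proves $|Y|_x\le|Y|$ for all $x$ and $Y$.

**Step 4: $g'=g$.** The set
$$\mathfrak z_0=\{Z\in\mathfrak z:|Z|_x=|Z|\text{ for all }x\}$$
is a linear subspace. Indeed, by Step 3 it is an intersection of null spaces of positive semidefinite forms.

Let $\gamma=\exp Y\in\Lambda\setminus\{1\}$. Let $c$ be a minimizing unit-speed $g$-geodesic from $1$ to $\gamma$, with velocity $W(t)+Z$. For every $p\in N$, the curve $pc$ joins $p$ to $\gamma p$. By Lemma 3(2),
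$$\ell(\gamma)=\ell'(\gamma)\le\operatorname{length}_{g'}(pc)\le\operatorname{length}_g(pc)=\ell(\gamma).$$
Equality for all $p$ forces $Z\in\mathfrak z_0$.

Integrating (11) along $c$ gives $\langle Z,Y\rangle\ge\ell(\gamma)/2$. Since $|Z|\le1$, we conclude that
$$\operatorname{dist}_g(1,\exp Y)\le2\,|\operatorname{pr}_{\mathfrak z_0}Y|\qquad(Y\in\log\Lambda).$$
If $\mathfrak z_0\ne\mathfrak z$, infinitely many points of the lattice $\log\Lambda$ lie within a bounded distance of a line orthogonal to $\mathfrak z_0$. Then a bounded subset of $N$ contains infinitely many points of $\Lambda$, which is impossible. So $\mathfrak z_0=\mathfrak z$ and $g'=g$. ∎

### Proof of Theorem C

We verify the hypothesis of Proposition 4 by a classical argument about aspherical manifolds (compare [CR]). Let $G$ be the centralizer of $\Gamma$ in $\operatorname{Isom}(\widetilde M')$.

First, $G$ is torsion-free. Suppose that $h\in G$ has prime order $\nu$. By Lemma 3(1) and Smith theory, its fixed set is nonempty and $\mathbb F_\nu$-acyclic. This set is a $\Gamma$-invariant submanifold, closed in $\widetilde M'$. Its quotient by $\Gamma$ has homology $H_*(\Gamma;\mathbb F_\nu)=H_*(M;\mathbb F_\nu)$, which is nonzero in degree $d$. So the fixed set has dimension $d$ and $h=1$, a contradiction.

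The identity component $G_0$ covers the compact group $\operatorname{Isom}(M')_0$, with kernel $G_0\cap\Gamma$. Since $G_0$ is torsion-free, $G_0\cong\mathbb R^j$, where $j=\dim\operatorname{Isom}(M')$. The kernel is a lattice of rank $j$ contained in the centre $Z(\Gamma)$. Hence
$$j\le\operatorname{rank}Z(\Gamma)=\dim Z(N)\le\dim\operatorname{Isom}(M)\le j .$$
So $G_0\cap\Gamma$ has finite index in $Z(\Gamma)$.

For each $\gamma\in\Lambda$ we can therefore find $i\ge1$ and $h\in G_0$ with $\gamma^i=h^i$. The elements $\gamma,h\in G$ commute and $G$ is torsion-free, so $\gamma=h$. Thus $\Lambda\subset G_0$. This inclusion extends linearly to a homomorphism $C\to G_0$, and Proposition 4 applies. ∎

## 6. Proof of Theorem D

Closed Riemannian manifolds with $C^1$ conjugate geodesic flows have the same volume [CK]. So it suffices to treat a $C^0$ conjugacy with $\operatorname{vol}M'\le\operatorname{vol}M$.

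We construct a Killing field on $M'$ and then apply Proposition 4. The construction adapts the coarea argument of Ivanov–Katz [IK] and the analysis of its equality case by Bangert–Croke–Ivanov–Katz [BCIK].

Let $Z$ be a unit vector spanning $\mathfrak z$. Then $\lambda=\|J_Z\|$, the group $\Lambda$ is generated by $\exp(\ell_0Z)$, and $\operatorname{vol}M=\ell_0\operatorname{vol}(\mathfrak v/L)$.

**Step 1: central loops have length at least $\ell_0$.** Consider a unit-speed geodesic in $N$ from $1$ to $\gamma\in\Lambda\setminus\{1\}$. Let $t$ be its length and $W+\beta Z$ its initial velocity.

If $W=0$, then $t\ge\ell_0$. Otherwise, the equation $\int_0^te^{\sigma\beta J_Z}W\,d\sigma=0$ forces $t\beta J_Z$ to have a nonzero eigenvalue in $2\pi i\mathbb Z$. Since $|\beta|\le1$, this gives $t\ge2\pi/\lambda\ge\ell_0$.

By Lemma 3(2), every loop in $M'$ representing a nontrivial element of $\Lambda$ has length at least $\ell_0$.

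**Step 2: a Jacobian inequality.** Fix an orthonormal basis $e_1,\dots,e_k$ of $\mathfrak v$. Let $u=(u_1,\dots,u_k):\widetilde M'\to\mathfrak v$ be Lipschitz, with $u(\gamma y)=u(y)+\pi(\gamma)$. We claim that
$$\int_{M'}|du_1\wedge\dots\wedge du_k|\ge\operatorname{vol}M . \tag{12}$$
By approximation in $W^{1,k}$, we may assume that $u$ is smooth. Let $\Pi:M'\to\mathfrak v/L$ be the induced map.

By Lemma 3(1), there is a homotopy equivalence $H:M'\to M$ inducing the identity of $\Gamma$. Its composition with the circle bundle projection $M\to\mathfrak v/L$ is homotopic to $\Pi$. By homotopy lifting, we may choose $H$ smooth and such that this composition equals $\Pi$.

Let $x$ be a regular value of $\Pi$. Then $H$ maps the closed one-manifold $\Pi^{-1}(x)$ to the circle of $M$ over $x$. A regular value of this restriction is a regular value of $H$, so it has an odd number of preimages. Some component of $\Pi^{-1}(x)$ therefore maps to the circle with nonzero degree. That component represents a nontrivial element of $\Lambda$, so its length is at least $\ell_0$. The coarea formula now gives (12).

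**Step 3: the equality case.** Take $u_i=u_{e_i}$ from Lemma 3(3). These functions are $1$-Lipschitz. By (12) and Hadamard's inequality,
$$\operatorname{vol}M\le\int_{M'}|du_1\wedge\dots\wedge du_k|\le\operatorname{vol}M'\le\operatorname{vol}M .$$
So the volumes are equal, and the forms $du_i$ are orthonormal almost everywhere.

Let $\varphi\in C^\infty(M')$. Applying (12) with one $u_i$ replaced by $u_i+\varphi$ gives $\int_{M'}|du_i+d\varphi|\ge\operatorname{vol}M'$. By the Cauchy–Schwarz inequality,
$$\int_{M'}|du_i+d\varphi|^2\ge\operatorname{vol}M'=\int_{M'}|du_i|^2 .$$
Thus each $u_i$ is weakly harmonic, and hence smooth. It follows that $\Pi$ is a Riemannian submersion.

By Step 2, every fibre has a component of length at least $\ell_0$ that represents a nontrivial element of $\Lambda$. The total length of the fibre varies continuously and has mean $\ell_0$. So every fibre is a single circle of length $\ell_0$. By Step 1 it minimizes length in its free homotopy class, so it is a geodesic. By the homotopy sequence of $\Pi$, its class generates $\Lambda$.

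The manifold $M'$ is orientable, being homotopy equivalent to $M$. So there is a unit vector field $\zeta$ tangent to the fibres. Choose its sign so that its orbits represent $\exp(\ell_0Z)$. Let $\theta$ be the dual one-form. The metric of $M'$ is $\sum_i du_i^2+\theta^2$, and
$$\mathcal L_\zeta du_i=0,\qquad \mathcal L_\zeta\theta=(\nabla_\zeta\zeta)^\flat=0 .$$
So $\zeta$ is a Killing field. Its lifted flow commutes with $\Gamma$, and at time $\ell_0$ it is the deck transformation $\exp(\ell_0Z)$. This is the action of $C$ required in Proposition 4. Hence $M'$ is isometric to $M$. ∎
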